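\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Dg}{\mathsf{D}}
\newcommand{\sfl}{\mathrm{sf}}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

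\title{Higgs bundles, split real forms and transcendence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which algebraic families of $\SL(n,\C)$-Higgs bundles have monodromies that satisfy a real algebraic equation. We prove a theorem of Ax--Lindemann type for the non-abelian Hodge correspondence: a subvariety that goes to infinity in a generic direction has real Zariski dense image in the character variety, unless it is a $\C^*$-orbit or its spectral line bundles are torsion. On a very general Riemann surface, the only proper subvarieties that dominate the Hitchin base and have semi-algebraic image are components of the locus of projectively real representations. The isogeny $\SL(4,\C)\to\SO(6,\C)$ carries the classification over to liftable $\SO(6,\C)$-Higgs bundles.
\end{abstract}

\maketitle

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$. Non-abelian Hodge theory gives a homeomorphism
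\[
\Psi:\CM\longrightarrow X
\]
from the moduli space of $\SL(n,\C)$-Higgs bundles on $\Sigma$ to the character variety of $\pi_1(\Sigma)$ \cite{H1,S1,S3}. Both spaces are algebraic varieties, but $\Psi$ is found by solving a nonlinear differential equation. Some constructions are nevertheless algebraic on both sides. Homomorphisms of groups give one class of examples, and real forms give another. Bradlow and Schaposnik \cite{BS} combine the two for the exceptional isogenies onto $\SO(4,\C)$ and $\SO(6,\C)$. Their treatment of real forms rests on a theorem of Schaposnik \cite[Theorem 4.12]{Sc}: in a regular fibre of the Hitchin map $h:\CM\to\CA$, the split real form is cut out by the equation $L^2\cong\CO$ on the spectral line bundle.

In this paper we prove a converse. We ask which algebraic conditions on spectral data force \emph{any} algebraic relation among the traces of the monodromy and their complex conjugates. For $Y\subset X$, put
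\[
Y^{\C}=\text{the Zariski closure of }\{(\rho,\bar\rho):\rho\in Y\}\text{ in }X\times X .
\]
We call $\dim_\C Y^\C$ the \emph{real Zariski dimension} of $Y$, and we call $Y$ \emph{real Zariski dense} if $Y^\C=X\times X$. Throughout, $n\geq2$, $(n,g)\ne(2,2)$, and $d=(n^2-1)(g-1)=\dim\CA$.

A point $a\in\CA$ is a \emph{direction at infinity} of $V\subset\CM$ if $h(u_k\cdot m_k)\to a$ for some $m_k\in V$ and some $u_k\to0$ in $\C^*$. Generic directions are specified in Definition \ref{generic}. Almost every point of $\CA$ is generic. We say that $V$ is \emph{torsion} if there is an $N\ge1$ such that $L^N\cong\CO$ at every point of $V$ that lies in a regular fibre.

\begin{theorem}\label{A}
Let $V\subset\CM$ be an irreducible closed subvariety with a generic direction at infinity. Then $\Psi(V)$ is real Zariski dense in $X$, unless $V$ is torsion or is the closure of a $\C^*$-orbit.
\end{theorem}

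The hypothesis holds whenever $V$ dominates $\CA$. So $\Psi(V)$ is real Zariski dense for every dominant $V$ of dimension greater than $d$. The theorem also applies to curves. For example, a very general affine line of Higgs fields on a general stable bundle gives a real surface in $X$ which is Zariski dense in all $4d$ real dimensions.

The second theorem singles out the points of order two among all torsion points. Let $\CM_\R\subset\CM$ be the locus where the monodromy satisfies $\bar\rho\cong\rho\otimes\chi$ for some $\chi\in\Hom(\pi_1(\Sigma),\mu_n)$. It is a closed complex subvariety which contains all $\SL(n,\R)$-Higgs bundles. Here and below, \emph{very general} means outside a countable union of closed sets of measure zero in Teichm\"uller space.

\begin{theorem}\label{B}
Let $\Sigma$ be very general, and let $V\subsetneq\CM$ be an irreducible closed subvariety which dominates $\CA$. The following are equivalent:
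\begin{enumerate}
\item $\Psi(V)$ is a semi-algebraic subset of $X$;
\item $\Psi(V)$ has real Zariski dimension at most $2d$;
\item $V$ is an irreducible component of $\CM_\R$.
\end{enumerate}
\end{theorem}

In rank one, $\Psi$ is given by exponentials of periods, and Simpson showed that the subvarieties which are complex algebraic on both sides are translates of subtori \cite{S2}. In higher rank there is no such formula, and we know of no earlier classification of this kind. Our substitute for the formula is Theorem \ref{monomial}: far out along almost every ray in $\CA$, each rational function on $X$ is asymptotic to a single monomial in the holonomies of a flat line bundle on the spectral curve.

This picture was predicted by Gaiotto, Moore and Neitzke \cite{GMN}. It also underlies the geometric $P=W$ conjecture of \cite{KNPS}, on which see the recent work of Huang and Su \cite{HS}. In rank two, a closely related description by shear-bend coordinates is due to Ott, Swoboda, Wentworth and Wolf \cite{OSWW}. We derive what we need from the exponential approximation of the Hitchin metric by the semi-flat metric, which was proved by Fredrickson \cite{Fr} and Mochizuki \cite{M2} following \cite{MSWW}. Theorem \ref{A} then follows from monodromy and a theorem of Ax.

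Leading asymptotics cannot tell one torsion point from another. For Theorem \ref{B} we vary $\Sigma$ and use Dehn twists. The idea of replacing a Dehn twist by the torus action that it generates comes from Goldman \cite{Go}.

Section \ref{background} collects the background. Section \ref{infinity} proves the monomial asymptotics. Theorem \ref{A} is proved in Section \ref{subvarieties} and Theorem \ref{B} in Section \ref{split}. Section \ref{maps} returns to the isogeny onto $\SO(6,\C)$ and records what our arguments leave open.

\section{Spectral data and the Hitchin fibration}\label{background}

\subsection{Periods and phases}
A point $a\in\CA=\bigoplus_{i=2}^nH^0(\Sigma,K^i)$ defines a spectral curve $\pi:S_a\to\Sigma$ with tautological one-form $\eta$. Let $\CA'\subset\CA$ be the open set where $S_a$ is smooth and simply branched, and put $\CM'=h^{-1}(\CA')$. Fix $K^{1/2}$. The rule $E=\pi_*(L\otimes\pi^*K^{(n-1)/2})$ identifies the fibre over $a\in\CA'$ with $\Prym(S_a,\Sigma)$ \cite{H2,BNR}.

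The lattices
\[
\Lambda=H_1(S_a,\Z)/\pi^*H_1(\Sigma,\Z)
\]
have rank $2d$ and form a local system on $\CA'$. Each $L\in\Prym(S_a,\Sigma)$ has a unique unitary flat connection $D_L$. Write $e^{i\theta_\gamma}$ for its inverse holonomy along $\gamma\in\Lambda$. The resulting \emph{phase} $\theta$ identifies the fibre with the compact torus $\T=\Hom(\Lambda,U(1))$. We put $\T_\C=\Hom(\Lambda,\C^*)$ and
\[
s_\gamma=2\re\oint_\gamma\eta,\qquad x_\gamma=\exp(s_\gamma+i\theta_\gamma).
\]
Thus $x_\gamma$ is the inverse holonomy of $D_L+\eta+\bar\eta$. We use inverse holonomy for representations of $\pi_1(\Sigma)$ as well. The functions $s\in\Hom(\Lambda,\R)$ are the flat local coordinates of the special K\"ahler structure on $\CA'$. Scaling the Higgs field by $t>0$ multiplies $s$ by $t$ and fixes $\theta$.

\subsection{Monodromy}\label{monodromy}
Let $\Lambda_0$ be the kernel of $\pi_*:H_1(S_a,\Z)\to H_1(\Sigma,\Z)$. We use the following results of Baraglia \cite{Ba}. The action of $\pi_1(\CA')$ on $H_1(S_a,\Z)$ is generated by the transvections $\gamma\mapsto\gamma\pm(\gamma\cdot\delta)\delta$ in the vanishing cycles $\delta$. These cycles generate $\Lambda_0$ and, up to sign, form a single orbit. As for any vanishing lattice, the monodromy group is therefore Zariski dense in the symplectic group of $\Lambda_0\otimes\Q=\Lambda\otimes\Q$.

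\begin{definition}\label{generic}
A point $a\in\CA'$ is \emph{generic} if $\oint_\gamma\eta\ne0$ for all nonzero $\gamma\in\Lambda$, and the Mumford--Tate group of $\Prym(S_a,\Sigma)$ is $\mathrm{GSp}(2d)$.
\end{definition}

Locally, the first condition fails on countably many analytic hypersurfaces. The second fails on a countable union of proper closed $\C^*$-invariant subvarieties of $\CA'$, namely the preimages of the proper special subvarieties of the moduli space of abelian varieties.

\subsection{Large Higgs fields}
On the stable locus, Hitchin's hyperk\"ahler metric $g_H$ has two distinguished complex structures: $I$, coming from $\CM$, and $J$, coming from $X$. On $\CM'$ there is also the semi-flat hyperk\"ahler metric $g_\sfl$. It has the same $I$ and the same $I$-holomorphic symplectic form. Its second complex structure $J_\sfl$ is the one for which the functions $x_\gamma$ are holomorphic. We rely on three known estimates.

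\begin{enumerate}
\item[(E1)] \cite{Fr,M2}. At the point $t\cdot m$ one has $|g_H-g_\sfl|_{g_\sfl}\le Ce^{-\varepsilon t}$ for $t\ge1$. We use this for families of rays, with $C$ and $\varepsilon>0$ locally uniform in $m\in\CM'$.
\item[(E2)] \cite[Lemma 2.7]{S1}. If the eigenvalues of the Higgs field are bounded by $t\ge1$, then its norm in the harmonic metric is $O(t)$. Hence parallel transport along a fixed loop is bounded by $e^{Ct}$. The same holds for each $f\in\C[X]$, since traces generate $\C[X]$.
\item[(E3)] \cite{M1}. Let $m\in\CM'$. Suppose that along a path $c$ the eigenvalues $\phi_j$ of the Higgs field satisfy $\re\phi_1(\dot c)>\dots>\re\phi_n(\dot c)$. Then, for $t\cdot m$, inverse parallel transport along $c$ has singular values $\exp(2t\re\int_c\phi_j+o(t))$ with respect to the harmonic metric.
\end{enumerate}

\subsection{The real locus}\label{real}
If $\rho$ corresponds to $(E,\Phi)$, then $\bar\rho$ corresponds to $(E^*,\Phi^t)$. This operation fixes $a$ and inverts $L$. Hence, as in \cite{Sc},
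\begin{equation}\label{realeq}
\CM_\R\cap\CM'=\{(a,L):L^2\in\pi^*\Jac(\Sigma)[n]\}.
\end{equation}
Each map $\rho\mapsto\bar\rho\otimes\chi^{-1}$ is an involution which is complex algebraic on $\CM$ and real algebraic on $X$. An irreducible component of $\CM_\R$ that dominates $\CA$ is the closure of a connected component of the fixed set of one of these involutions on the stable locus. Its image in $X$ is therefore semi-algebraic of dimension $2d$. This shows that (3) implies (1) and (2) in Theorem \ref{B}.

\section{The character variety at infinity}\label{infinity}

Fix $a_0\in\CA'$, put $s_0=s(a_0)$, and choose a Euclidean norm on $\Hom(\Lambda,\R)$. Over a conical neighbourhood of the ray $\R_{>0}\cdot a_0$, the pair $(s,\theta)$ gives coordinates on $\CM$. A \emph{sector} is a subset
\[
\{(s,\theta): s\in\mathcal C,\ |s|>R,\ \theta\in\T\},
\]
where $\mathcal C$ is a small open cone containing $s_0$. A function is \emph{negligible} if it is $O(e^{-\varepsilon|s|})$ on some sector, for some $\varepsilon>0$. The map $x=(x_\gamma)$ identifies each sector with an open subset of $\T_\C$, which we also call a sector.

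\subsection{Holomorphic coordinates}

\begin{lemma}\label{chart}
On some sector there is a $J$-holomorphic open embedding $y$ into $\T_\C$ such that each $y_\gamma/x_\gamma-1$ is negligible. Its image contains a sector.
\end{lemma}

\begin{proof}
The period matrix of the fibres is invariant under scaling. So on a sector $g_\sfl$ is uniformly equivalent to the flat metric in the coordinates $(s,\theta)$, and $g_\sfl$ and $I$ have bounded derivatives of all orders.

The metric $g_H$ is Ricci-flat and K\"ahler for $I$. By (E1) it is uniformly equivalent to $g_\sfl$. The interior estimates of Calabi and Evans--Krylov, applied on balls of fixed radius, bound all its derivatives. Interpolating with (E1), we find that all derivatives of $g_H-g_\sfl$ are negligible. Since $J$ is determined by the metric and the $I$-holomorphic symplectic form, $J-J_\sfl$ and its derivatives are negligible too.

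Let $v=\kappa s_0/|s_0|$ with $\kappa>1$ close to $1$, and put
\[
u=\sqrt{1+|s|^2},\qquad \varrho=u-\langle v,s\rangle+R,\qquad \mathcal D=\{(s,\theta):\varrho<0\}.
\]
For $R$ large, $\mathcal D$ lies in a sector where the estimates above hold, and it contains a smaller sector. The function $u$ has bounded gradient, and its Hessian is bounded and at least $u^{-3}$. A power of $u$ dominates any negligible error. Hence, for $R$ large, the functions $u$, $\varrho$ and $u-2\langle v,s\rangle$ have $J$-Levi forms at least $c\,u^{-3}g_H$ on $\mathcal D$, with $c>0$. In particular $u-\log(-\varrho)$ is a strictly plurisubharmonic exhaustion, and $(\mathcal D,J)$ is Stein.

Let $\gamma$ run through a basis of $\Lambda$. The form $\zeta=\bar\partial_J(s_\gamma+i\theta_\gamma)$ is globally defined on $\mathcal D$, $\bar\partial_J$-closed and negligible. Take the weight $\varphi=\delta(u-2\langle v,s\rangle)$, so that
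\[
-2\delta\kappa|s|\le\varphi\le-\delta|s|\quad\text{on }\mathcal D.
\]
For small $\delta>0$ the integral $\int_{\mathcal D}u^3|\zeta|^2e^{-\varphi}$ is finite. The canonical bundle has a parallel trivialization. H\"ormander's theorem \cite[VIII.6.1]{De} therefore gives a function $w_\gamma$ with
\[
\bar\partial_Jw_\gamma=\zeta,\qquad \int_{\mathcal D}|w_\gamma|^2e^{\delta|s|}<\infty .
\]
By interior elliptic estimates, $w_\gamma$ and $dw_\gamma$ are negligible. Put $y_\gamma=x_\gamma e^{-w_\gamma}$. This function is $J$-holomorphic.

In logarithmic coordinates, $y$ is the identity plus a periodic map which is small in $C^1$. So it is injective over a smaller convex truncated cone. By the contraction principle its image contains a sector.
\end{proof}

\subsection{Leading monomials}
We call $a_0$ \emph{irrational} if $s_\gamma(a_0)\neq0$ for all nonzero $\gamma\in\Lambda$. Almost every point of $\CA'$ is irrational.

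\begin{theorem}\label{monomial}
Let $a_0$ be irrational. For each nonzero $f\in\C(X)$ there are $\nu(f)\in\Lambda$ and $c(f)\in\C^*$ such that, on some sector,
\[
f\circ\Psi=c(f)\,x_{\nu(f)}\,(1+\text{negligible}).
\]
The homomorphism $\nu:\C(X)^*\to\Lambda$ has image of finite index.
\end{theorem}

\begin{proof}
For the first statement we may assume that $f$ is regular. By Lemma \ref{chart}, $f$ is a holomorphic function of $y$ on a sector of $\T_\C$. So it has an absolutely convergent Laurent expansion $\sum c_\gamma y_\gamma$. This expansion is nonzero because $X$ is irreducible \cite{S3}.

By (E2) and Cauchy's inequalities, $|c_\gamma|\le\exp(C|s|-s_\gamma)$ throughout the sector. Let $s$ tend to infinity along the rays through a small ball around $s_0$. We obtain $C',r>0$ such that
\[
c_\gamma\neq0\quad\Longrightarrow\quad s_\gamma(a_0)\le C'-r|\gamma| .
\]
Hence $s_\gamma(a_0)$ attains a maximum on the set of exponents that occur. By irrationality it does so at a unique exponent $\nu$. The same inequality gives $r'>0$ such that $s_{\gamma-\nu}(a_0)\le-r'|\gamma-\nu|$ for all other exponents that occur. On a smaller cone these exponents therefore satisfy $s_{\gamma-\nu}\le-\varepsilon|s|$. By absolute convergence at one point of that cone, $f/(c_\nu y_\nu)-1$ is negligible. This proves the first statement.

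The map $f\mapsto-s_{\nu(f)}(a_0)$ is a valuation of $\C(X)$. If $\nu(f)=0$, then $f-c(f)$ is zero or has positive valuation, so the residue field is $\C$. Choose a smooth projective compactification of the locus of irreducible characters whose boundary is a simple normal crossing divisor. The centre of the valuation is a closed point $p$ of this compactification.

Put $F_t=\Psi(h^{-1}(t\cdot a_0))$. For large $t$, the torus $F_t$ lies in any given dense Zariski open subset of $X$. Every function that is regular at $p$ converges uniformly on $F_t$ to its value at $p$. So for large $t$ the torus $F_t$ lies in a punctured polydisc
\[
B=(\Delta^*)^k\times\Delta^{2d-k}\subset X
\]
centred at $p$, whose coordinates $z_1,\dots,z_{2d}$ are rational functions.

The K\"ahler form $\omega_I$ is closed on $B$. Since $F_t$ is a compact $I$-complex manifold, $\int_{F_t}\omega_I^d>0$. Thus $[F_t]\neq0$ in $H_{2d}(B)$. It follows that $k=2d$ and that the map $F_t\to B\simeq(S^1)^{2d}$ has nonzero degree. Up to sign, this degree is $\det(\nu(z_1),\dots,\nu(z_{2d}))$.
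\end{proof}

\begin{remark}\label{dense}
In particular, a single ray $\R_{>0}\cdot m$ over an irrational point has Zariski dense image in the complex variety $X$.
\end{remark}

\begin{corollary}\label{phases}
Let $a_0$ be irrational, and suppose that $Y\subset X$ is not real Zariski dense. Then there are a nonzero Laurent polynomial $P$ on $\T_\C$, a sector, and $\varepsilon>0$ such that $P(\theta)=O(e^{-\varepsilon|s|})$ on the intersection of $\Psi^{-1}(Y)$ with that sector.
\end{corollary}

\begin{proof}
Choose $z_1,\dots,z_{2d}\in\C(X)$ with independent exponents $\nu(z_j)$. Since $\dim Y^\C<4d$, some nonzero polynomial $\sum F_{pq}z^p\bar z^q$ vanishes on $Y$ wherever the $z_j$ are defined. Among the sums $p+q$ with $F_{pq}\neq0$, exactly one, say $\mu$, maximizes $s_{\nu(z^\mu)}(a_0)$. Divide the relation by $\exp s_{\nu(z^\mu)}$ and apply Theorem \ref{monomial}. This gives the estimate for
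\[
P=\sum_{p+q=\mu}F_{pq}\,c(z^p)\overline{c(z^q)}\,\exp\big(i\theta_{\nu(z^{p-q})}\big).
\]
The exponents $\nu(z^{p-q})$ in this sum are distinct, so $P\neq0$.
\end{proof}

\section{Subvarieties of the Hitchin fibration}\label{subvarieties}

In this section we prove Theorem \ref{A}. Let $V$ have a generic direction at infinity $a$, and suppose that $\Psi(V)$ is not real Zariski dense. Let $V^\circ$ be the smooth locus of $V\cap\CM'$. It is a nonempty connected manifold. On its universal cover $\widetilde V$ the local system $\Lambda$ is trivial, and the phase is a real analytic map $\theta:\widetilde V\to\T$.

\subsection{From asymptotic to exact relations}

\begin{proposition}\label{exact}
There is a nonzero Laurent polynomial $P$ on $\T_\C$ such that $P\circ\theta=0$ on $\widetilde V$.
\end{proposition}

\begin{proof}
Each $e^{i\phi}\cdot a$ is also a direction at infinity. As $a$ is generic, we can choose $\phi$ so that $a_0=e^{i\phi}\cdot a$ is irrational. Let $\mathcal V\subset\CM\times\C$ be the closure of
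\[
\{(m,u): u\neq0,\ u^{-1}\cdot m\in V\}.
\]
It is irreducible. Since $h$ is proper, it contains a point $(m_0,0)$ with $h(m_0)=a_0$. The function $u$ is nonconstant on $\mathcal V$, hence open. So $(m_0,0)$ is in the closure of $\mathcal V_+=\mathcal V\cap\{u\in\R_{>0}\}$.

Take $P$ from Corollary \ref{phases}, with $Y=\Psi(V)$. Since $\theta$ is invariant under scaling,
\[
|P(\theta(m))|\le Ce^{-\varepsilon/u}\qquad\text{for }(m,u)\in\mathcal V_+\text{ near }(m_0,0).
\]
Suppose that the semi-analytic set $\mathcal V_+\cap\{P\circ\theta\neq0\}$ accumulates at $(m_0,0)$. The curve selection lemma gives a real analytic arc from $(m_0,0)$ into this set. Along the arc, $P\circ\theta$ is a nonzero analytic function which vanishes to infinite order. This is impossible.

Thus $P\circ\theta$ vanishes on $\mathcal V_+$ near $(m_0,0)$. Fixing $u$, we see that it vanishes on a nonempty open subset of $V$. It then vanishes on $\widetilde V$ by analytic continuation.
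\end{proof}

\subsection{Varying spectral curves}

\begin{proposition}\label{varying}
If $h(V^\circ)$ is not contained in one $\C^*$-orbit, then $V$ is torsion.
\end{proposition}

\begin{proof}
We first check that the period map of the Prym varieties is nonconstant on $V^\circ$. Otherwise the curve $S$ is constant by Torelli's theorem, and there are finitely many maps $\pi:S\to\Sigma$ by the theorem of de Franchis. Moreover $H^0(S,\pi^*K)=\pi^*H^0(\Sigma,K)\oplus\C\eta$, so $\pi$ determines the trace-free section $\eta$ up to a scalar. The irreducible set $h(V^\circ)$ would then lie in one $\C^*$-orbit.

The generic Mumford--Tate group over $V^\circ$ is $\mathrm{GSp}(2d)$. If it were smaller, $h(V^\circ)$ would lie in one of the closed $\C^*$-invariant subvarieties described after Definition \ref{generic}, and so would $a$. By the normality theorem \cite[Theorem 1]{An}, the connected algebraic monodromy group is normal in $\mathrm{Sp}(2d)$. It is nontrivial because the period map is nonconstant. So the image $\Gamma$ of $\pi_1(V^\circ)$ is Zariski dense in $\mathrm{Sp}(2d)$. In particular, each subgroup of finite index in $\Gamma$ acts irreducibly on $\Lambda\otimes\Q$.

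Let $\Theta\subset\T_\C$ be the Zariski closure of $\theta(\widetilde V)$. It is irreducible and $\Gamma$-invariant, and $\Theta\neq\T_\C$ by Proposition \ref{exact}. By Bieri and Groves \cite{BG}, its tropicalization is a finite union of rational cones of dimension $\dim\Theta$. The linear spans of these cones are permuted by $\Gamma$. Irreducibility forces $\dim\Theta=0$.

So $\Theta$ is a point fixed by $\Gamma$. The fixed points of $\Gamma$ form a finite subgroup of $\T_\C$, again by irreducibility. Hence $\theta$ is a constant of finite order.
\end{proof}

\subsection{A fixed spectral curve}
We use the following theorem of Ax \cite[Theorem 1]{Ax}. Let $\mathcal G$ be a connected complex algebraic group and $\mathcal B$ a connected analytic subgroup. Let $Q\subset\mathcal B$ be an irreducible analytic germ at the identity, with Zariski closure $W$. If $W$ generates $\mathcal G$, then
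\begin{equation}\label{ax}
\dim\mathcal G\le\dim\mathcal B+\dim W-\dim Q .
\end{equation}

\begin{proposition}\label{fixed}
If $h(V^\circ)$ is contained in one $\C^*$-orbit, then $V$ is the closure of a $\C^*$-orbit.
\end{proposition}

\begin{proof}
The orbit is $\C^*\cdot a$. The abelian variety $F=h^{-1}(a)$ is simple because $a$ is generic. The scaling map $F\times\C^*\to h^{-1}(\C^*\cdot a)$ is finite, and the phase does not depend on the second factor. Take an irreducible component of the preimage of $V$. If it projects to a point of $F$, we are done. Otherwise Proposition \ref{exact} gives an irreducible algebraic curve $Y\subset F\cong\T$ on which a nonzero Laurent polynomial $P$ vanishes. After a translation we may assume that $0$ is a smooth point of $Y$.

Put $\mathcal G=F\times\bar F\times\T_\C$, which has dimension $4d$. Let $\mathcal B$ be the complexification of the diagonal copy of the real torus $\T$. It has dimension $2d$ and is locally isomorphic to $F\times\bar F$. Let $Q\subset\mathcal B$ be the germ that lifts $Y\times\bar Y$. It is the complexification of the real surface $Y$, so $P$ vanishes on it. Hence
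\[
W\subset Y\times\bar Y\times\{P=0\},\qquad\dim W\le2d+1.
\]
A connected algebraic subgroup of $\mathcal G$ is the product of an abelian subvariety and a subtorus. The curve $Y$ generates $F$. So $Y\times\bar Y$ generates $F\times\bar F$, and no nontrivial character of $\T$ is trivial on $Y$. Thus $W$ generates $\mathcal G$. Now \eqref{ax} reads $4d\le2d+(2d+1)-2$, a contradiction.
\end{proof}

Propositions \ref{varying} and \ref{fixed} prove Theorem \ref{A}.

\section{Torsion points and the split real form}\label{split}

We now finish the proof of Theorem \ref{B}. Let $V$ satisfy (1) or (2). In both cases $\Psi(V)$ is not real Zariski dense. Every point of $\CA$ is a direction at infinity of $V$, so $V$ is torsion by Theorem \ref{A}. Thus, for some $N$, the set $V\cap\CM'$ is a connected component of the $N$-torsion locus, which is a finite \'etale cover of $\CA'$.

Put $Z=\Psi(V\cap\CM')$. This is a connected real analytic manifold of dimension $2d$, and it is Zariski dense in $X$ by Remark \ref{dense}. Under either hypothesis $\dim Z^\C\le2d$. Hence
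\begin{equation}\label{finite}
Z^\C\text{ is irreducible, and both projections }Z^\C\to X\text{ are dominant and generically finite.}
\end{equation}
We must show that $V\subset\CM_\R$.

\subsection{Varying the Riemann surface}
Choose finite-dimensional subspaces $\mathcal P_1\subset\mathcal P_2\subset\cdots$ which exhaust $\C[X\times X]$. We view their elements as functions on $X$ through $\rho\mapsto(\rho,\bar\rho)$. For $Y\subset X$, let $r_k(Y)$ be the dimension of the space of restrictions of $\mathcal P_k$ to $Y$. The next lemma is the only place where we need $\Sigma$ to be very general.

\begin{lemma}\label{hilbert}
Let $\Sigma$ be very general, and let $Z$ be the image of any component of any torsion locus in $\CM'$. Then there is a subgroup $\Gamma$ of finite index in the mapping class group such that $r_k(\phi Z)\le r_k(Z)$ for all $\phi\in\Gamma$ and all $k$.
\end{lemma}

\begin{proof}
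Fix $N$. The $N$-torsion loci form a smooth algebraic family over the moduli of curves with a theta characteristic and a level structure. Pass to a connected finite \'etale cover $\mathcal S$ of a dense Zariski open subset of the base. We can arrange that the family over $\mathcal S$ is a disjoint union of smooth families with connected fibres. Let $\mathcal Z\to\mathcal S$ be one of them. The image $\Gamma$ of $\pi_1(\mathcal S)$ in the mapping class group has finite index.

Pull back to the universal cover $\widetilde{\mathcal S}$. Non-abelian Hodge theory gives a map $\widetilde{\mathcal Z}\to X$. This map is real analytic, by the implicit function theorem for Hitchin's equations at stable points. The images $Z_\sigma$ of the fibres are permuted by $\Gamma$.

Let $r$ be the maximum of $r_k(Z_\sigma)$ over $\sigma\in\widetilde{\mathcal S}$. For suitable $f_1,\dots,f_r\in\mathcal P_k$, the determinant $\det(f_j(z_i))$ is a nonzero analytic function on the $r$-fold fibre product of $\widetilde{\mathcal Z}$, which is a connected manifold. The set of $\sigma$ over which it vanishes identically is closed and has measure zero. Remove the images of these sets from Teichm\"uller space, for all $k$, $N$ and $\mathcal Z$. Remove also the curves omitted in forming the bases $\mathcal S$. For the remaining $\Sigma$, every $r_k(Z)$ is maximal in its family.
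\end{proof}

\subsection{Dehn twists}
Let $\alpha,\beta$ be the first pair in a standard generating system of $\pi_1(\Sigma)$. Let $\Dg\subset\SL(n,\C)$ be the diagonal torus. If $\rho(\beta)\in\Dg$ and $\tau\in\Dg$, define $\rho\cdot\tau$ by replacing $\rho(\alpha)$ with $\rho(\alpha)\tau$ and keeping the other generators. This is again a representation. The Dehn twist $T_\beta$ sends $\rho$ to $\rho\cdot\rho(\beta)$.

Choose a small connected open set $O\subset Z$ on which $\rho(\beta)$ has distinct eigenvalues. Choose representatives $\rho_z$, depending analytically on $z\in O$, with $\rho_z(\beta)\in\Dg$. Put
\[
\ell(z)=(\rho_z(\beta),\bar\rho_z(\beta))\in\Dg\times\Dg .
\]
Let $H_\beta\subset\Dg\times\Dg$ be the smallest subtorus that has a coset containing $\ell(O)$.

\begin{remark}\label{handle}
The set $O$ is Zariski dense in $X$. Every pair of matrices occurs as $(\rho(\alpha),\rho(\beta))$ for some $\rho$, because $g\ge2$. So the pairs $(\rho_z(\alpha),\rho_z(\beta))$ are Zariski dense in $\SL(n,\C)\times\Dg$ modulo conjugation by $\Dg$.
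\end{remark}

\begin{proposition}\label{torus}
For all $z\in O$ and $(\tau,\tau')\in H_\beta$, the point $(\rho_z\cdot\tau,\bar\rho_z\cdot\tau')$ lies in $Z^\C$. The first projection $H_\beta\to\Dg$ is an isogeny.
\end{proposition}

\begin{proof}
For $\xi=(\tau,\tau')$, write $z\xi$ for the point of $X\times X$ in the statement. Let $f\in\mathcal P_k$ vanish on $Z$, and put $r=r_k(Z)$. Choose $f_1,\dots,f_r\in\mathcal P_k$ which are independent on $Z$, and hence on $O$. Set $f_{r+1}=f$. For $z_1,\dots,z_{r+1}\in O$, consider the regular function
\[
\mathrm D(\xi_1,\dots,\xi_{r+1})=\det\big(f_j(z_i\xi_i)\big)
\]
on $(\Dg\times\Dg)^{r+1}$. Choose $e\ge1$ with $T_\beta^e\in\Gamma$. By Lemma \ref{hilbert}, the $r+1$ functions $f_j$ are dependent on $T_\beta^{eq}Z$ for every $q\in\Z$. So $\mathrm D$ vanishes on the cyclic group generated by $(\ell(z_i)^e)_i$.

A relation $\prod_i\chi_i(\ell(z_i))^e=1$ among characters holds identically on $O^{r+1}$ only if each $\chi_i\circ\ell$ is constant, that is, only if each $\chi_i$ is trivial on $H_\beta$. Hence, for almost all $(z_i)$, the Zariski closure of the cyclic group contains $H_\beta^{r+1}$. By continuity, $\mathrm D$ vanishes on $H_\beta^{r+1}$ for all $(z_i)$. Taking $\xi_1=\dots=\xi_r=1$ gives
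\[
\det\big(f_j(z_i)\big)_{i,j\le r}\cdot f(z_{r+1}\xi_{r+1})=0 .
\]
The first factor is nonzero for suitable $z_1,\dots,z_r$. This proves the first statement.

By Remark \ref{handle}, the projection $H_\beta\to\Dg$ is surjective. Suppose that its kernel contains a nontrivial subtorus $1\times\Dg'$. For general $z$, no nonempty sum of diagonal entries of $\rho_z(\alpha)$ vanishes. So $\tr(\bar\rho_z(\alpha)\tau')$ is nonconstant on $\Dg'$. The fibre of the first projection $Z^\C\to X$ then has positive dimension at $(\rho_z,\bar\rho_z)$. These points are Zariski dense in $Z^\C$, which contradicts \eqref{finite}.
\end{proof}

The proposition applies in the same way to any nonseparating simple closed curve, and in particular to $\alpha$. We also need a fact about eigenvalues.

\begin{lemma}\label{Sn}
Let $H\to\Dg$, $\xi\mapsto\tau$, be an isogeny of tori. For $A$ in a dense Zariski open subset of $\SL(n,\C)$, the eigenvalues of $A\tau$, as algebraic functions on $H$, have monodromy group $S_n$.
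\end{lemma}

\begin{proof}
The condition says that the cover of $H$ which orders the eigenvalues is irreducible. This is a constructible condition on $A$, so it suffices to verify it on a nonempty Euclidean open set. Take $A=\exp(\epsilon B)$, where $B$ has no zero off-diagonal entry and $\epsilon$ is small.

On a large connected compact set away from the walls $\tau_i=\tau_j$, the eigenvalues are close to the $\tau_j$ and are labelled by them. Near a general point of the wall $\tau_i=\tau_j$, put $\log(\tau_i/\tau_j)=\epsilon w$. The squared difference of the two nearby eigenvalues is
\[
\epsilon^2\tau_j^2\big((w+B_{ii}-B_{jj})^2+4B_{ij}B_{ji}+O(\epsilon)\big).
\]
This has a simple zero. A small loop around it lifts to $H$ and has monodromy $(ij)$. These transpositions generate $S_n$.
\end{proof}

\subsection{A special direction}
Choose a Jenkins--Strebel differential $q$ on $\Sigma$ with a closed horizontal trajectory $c$ homotopic to $\alpha$. Let $a_*\in\CA$ be the point with eigenvalues $(n+1-2j)\sqrt q$, for $j=1,\dots,n$. Choose an irrational point $a_0\in\CA'$ close to $a_*$. Then $c$ satisfies the hypothesis of (E3) over a neighbourhood of $a_0$. Its preimage in $S=S_{a_0}$ consists of $n$ loops $\gamma_1,\dots,\gamma_n$, ordered as in (E3).

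\begin{lemma}\label{special}
The classes $\gamma_1,\dots,\gamma_{n-1}$ are independent in $\Lambda$, and $\gamma_1\cdot\Lambda_0=\Z$. On a sector around $a_0$, the eigenvalues of $\rho(\alpha)$ satisfy
\[
\lambda_j=c_j\,x_{\gamma_j}(1+o(1))\qquad(|s|\to\infty)
\]
for constants $c_j\in\C^*$.
\end{lemma}

\begin{proof}
Over a zero of $q$, all sheets of the reduced curve $S_{a_*}$ meet in one point. The preimage in $S$ of a small disc around that zero is a Milnor fibre of a plane curve germ, so it is connected. Take a loop based in this disc which crosses $c$ once. Lift it to the path that crosses $\gamma_i$, and close the path up over the disc. We obtain cycles $\gamma_i^*$ with $\gamma_j\cdot\gamma_i^*=\delta_{ij}$, all with the same image in $H_1(\Sigma,\Z)$. The classes $\gamma_i^*-\gamma_n^*$ lie in $\Lambda_0$, which is orthogonal to $\pi^*H_1(\Sigma,\Z)$. This proves the first sentence.

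Fix a ray over a point $a$ near $a_0$. For $1\le k<n$, put $Q_t=\wedge^k\rho(\alpha)$ and $b=s_{\gamma_1+\dots+\gamma_k}(a)$. By (E3) applied to $c$,
\[
Q_t=e^{tb+o(t)}\big(v_tw_t^*+O(e^{-\varepsilon t})\big)
\]
for unit vectors $v_t,w_t$. By (E3) applied to $c$ traversed twice, $\|Q_t^2\|=e^{2tb+o(t)}$. Hence $|w_t^*v_t|=e^{o(t)}$, and so $|\tr Q_t|=e^{tb+o(t)}$. This holds for an open set of points $a$. Comparing with Theorem \ref{monomial}, we get
\[
\nu(\tr\wedge^k\rho(\alpha))=\gamma_1+\dots+\gamma_k .
\]
Since $s_{\gamma_1}>\dots>s_{\gamma_n}$, the roots of the characteristic polynomial are asymptotic to the ratios of these successive traces.
\end{proof}

\begin{proposition}\label{trace}
There is a constant $\kappa\in\C^*$ such that $\overline{\tr\rho(\alpha)}=\kappa\,\tr\rho(\alpha)$ on $Z$.
\end{proposition}

\begin{proof}
Consider one sheet of $V$ in the sector of Lemma \ref{special}. Apply Proposition \ref{torus} to $\alpha$. Since $H_\alpha\to\Dg$ is an isogeny, there is a rational linear endomorphism $M$ of the Lie algebra of $\Dg$ such that
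\[
\overline{\log\lambda}=M\log\lambda+\text{constant}
\]
on an open subset of the sheet, and hence on all of it. Take real parts. By Lemma \ref{special}, the vector $(1-M)(s_{\gamma_1},\dots,s_{\gamma_n})$ is bounded on the sector. As $\gamma_1,\dots,\gamma_{n-1}$ are independent, $M=1$. So on this sheet
\[
\bar\lambda_j=\kappa_j\lambda_j
\]
for constants $\kappa_j$. We claim that the $\kappa_j$ are equal.

Choose the open set $O$ of Proposition \ref{torus}, for the curve $\beta$, inside the image of this sheet. Let $z\in O$ be general. Then $Z^\C$ is smooth at $(\rho_z,\bar\rho_z)$, and by Remark \ref{handle} the matrix $A=\rho_z(\alpha)$ satisfies Lemma \ref{Sn} for $H_\beta\to\Dg$. Near this point, $O$ is a totally real submanifold of $Z^\C$ of maximal dimension. So the holomorphic identity
\[
\tr\rho'(\alpha)=\sum_j\kappa_j\lambda_j(\rho(\alpha)),
\]
which holds on $O$, holds for all nearby $(\rho,\rho')\in Z^\C$. By Proposition \ref{torus},
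\[
\tr(\bar A\tau')=\sum_j\kappa_j\lambda_j(A\tau)
\]
for all $(\tau,\tau')\in H_\beta$ near the identity. The left side is single-valued on $H_\beta$. Continue the right side along a loop with monodromy $(ij)$ and subtract. This gives $(\kappa_i-\kappa_j)(\lambda_i-\lambda_j)=0$, which proves the claim.

The asserted identity thus holds on $O$. It extends to the connected manifold $Z$ by analytic continuation.
\end{proof}

\subsection{The order of the spectral line bundle}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Omega\subset\T$ be the set of phases of the points of $V$ over $a_0$. It is invariant under $\pi_1(\CA',a_0)$. Let $\theta\in\Omega$, and go to infinity along the corresponding ray in $V$. By Lemma \ref{special}, $\tr\rho(\alpha)=c_1x_{\gamma_1}(1+o(1))$. Proposition \ref{trace} gives
\[
e^{2i\theta_{\gamma_1}}=\bar c_1/(\kappa c_1).
\]
The right side does not depend on $\theta\in\Omega$. Applying the transvection in a vanishing cycle $\delta$, we see that $(\gamma_1\cdot\delta)\,\delta$ belongs to
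\[
\Lambda_1=\{\gamma\in\Lambda_0:e^{2i\theta_\gamma}=1\text{ for all }\theta\in\Omega\}.
\]
The subgroup $\Lambda_1$ is invariant under monodromy, and the vanishing cycles form one orbit up to sign. So $(\gamma_1\cdot\delta)\,\delta'\in\Lambda_1$ for all vanishing cycles $\delta,\delta'$. The vanishing cycles generate $\Lambda_0$, and $\gamma_1\cdot\Lambda_0=\Z$ by Lemma \ref{special}. Hence $\Lambda_1=\Lambda_0$.

It follows that, for each point of $V$ over $a_0$, the holonomy of $L^2$ factors through $H_1(S,\Z)/\Lambda_0=H_1(\Sigma,\Z)$. Thus $L^2\cong\pi^*\chi$ for some $\chi\in\Jac(\Sigma)$. Taking norms gives $\chi^n\cong\CO$. This condition is locally constant on the torsion locus, so it holds on all of $V\cap\CM'$. By \eqref{realeq}, $V$ is a component of $\CM_\R$. The converse implications were proved in \S\ref{real}.
\end{proof}

\section{The rank 3 isogeny and concluding remarks}\label{maps}

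Take $n=4$. The isogeny $\SL(4,\C)\to\SO(6,\C)$ induces a finite map $\CI_3$ from $\CM$ onto the component $\CM^0_{\SO(6,\C)}$ where $w_2=0$. This map covers an isomorphism of Hitchin bases. On regular fibres it is the homomorphism $L\mapsto\CI_3(L)$ described in \cite{BS}, where $\CI_3(L)$ is a line bundle on the six-fold cover $\hat\pi_6:\hat S_6\to\Sigma$. Its kernel is $\pi^*\Jac(\Sigma)[2]$. Also $\CI_3(\pi^*\chi)=\hat\pi_6^*\chi^2$, because $\wedge^2(E\otimes\chi)=\wedge^2E\otimes\chi^2$.

\begin{corollary}
Let $\Sigma$ be very general, and let $V\subsetneq\CM^0_{\SO(6,\C)}$ be an irreducible closed subvariety which dominates the Hitchin base. Then the image of $V$ in the character variety is semi-algebraic if and only if, at a general point of $V$, the square of the spectral line bundle lies in $\hat\pi_6^*\Jac(\Sigma)[2]$.
\end{corollary}

\begin{proof}
Let $V'$ be a component of $\CI_3^{-1}(V)$ that maps onto $V$. By the facts above, $\CI_3(L)^2\in\hat\pi_6^*\Jac(\Sigma)[2]$ if and only if $L^2\in\pi^*\Jac(\Sigma)[4]$. So the condition on line bundles says that $V'\subset\CM_\R$. The map of character varieties is algebraic, so this condition is sufficient.

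Conversely, suppose that the image of $V$ is semi-algebraic. Then $\Psi(V')$ lies in a semi-algebraic set of dimension $2\dim V<4d$. By Theorem \ref{A}, $V'$ is torsion, so $\dim V=d$. Hence $V'$ satisfies condition (2) of Theorem \ref{B}.
\end{proof}

\begin{remark}
Three questions are not settled here.
\begin{enumerate}
\item Theorem \ref{A} holds on every $\Sigma$, but we exclude the torsion components outside $\CM_\R$ only for very general $\Sigma$.
\item For those components we show that the real Zariski dimension exceeds $2d$. We do not show that it equals $4d$.
\item We treat only $\SL(n,\C)$ and the liftable component for $\SO(6,\C)$. An extension to all simple groups would first require the analogue of \textup{(E1)}.
\end{enumerate}
\end{remark}

\end{document}
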